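\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\title{Hyperbolic components on curves of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider curves of polynomials of degree $d$ on which $d-2$ critical points are periodic, and prove that all their bounded hyperbolic components are Jordan disks. For $d=3$ this is a conjecture of Milnor, proved by X.~Wang. The main step applies to any one-parameter family whose free critical points escape simultaneously, and in particular to every special curve. In such a family, each hyperbolic component of the connectedness locus has a locally connected boundary.
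\end{abstract}

\subjclass[2020]{Primary 37F46; Secondary 37F10, 37F20}
\keywords{hyperbolic component, critical relation, Jordan curve, rigidity}
\maketitle

\section{Introduction}\label{int}

The space of monic centered polynomials of degree $d$ has dimension $d-1$, so $d-2$ conditions on the critical orbits cut out a curve. The best known examples are Milnor's curves $\mathcal S_p$ of cubic polynomials with a critical point of period $p$. Milnor conjectured that their bounded hyperbolic components are Jordan disks \cite{M2}. This was proved for $p=1$ by Faught \cite{F} and Roesch \cite{R}, and for all $p$ by Wang \cite{W}, who pointed to curves defined by critical relations in higher degree as the next case. In higher degree, Roesch \cite{R} treated polynomials with a fixed critical point of maximal order. Cao, Wang and Yin \cite{CWY1} treated the \emph{capture} components of families defined by periodic critical relations, that is, those whose free critical points lie in strictly preperiodic Fatou components.

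Our first aim is to settle the question for all degrees, all periods and all types of components. Fix $d\geq3$ and positive integers $m_1,\dots,m_k,p_1,\dots,p_k$ with $\sum m_i=d-2$. Let $\mathcal S$ be the algebraic set of tuples $(f,c_1,\dots,c_k,c)$, where $f$ is monic and centered of degree $d$ and
$$f'(z)=d\,(z-c)\prod_{i}(z-c_i)^{m_i},\qquad f^{p_i}(c_i)=c_i\quad(1\le i\le k).$$

\begin{thm}\label{main}
Let $\Lambda$ be the normalization of an irreducible curve in $\mathcal S$. Every hyperbolic component in the connectedness locus of $\Lambda$ is a Jordan disk: its closure is homeomorphic to $\overline\D$ and its boundary is a Jordan curve.
\end{thm}

The difficult part of Theorem \ref{main} holds in a much wider setting. Let $\Lambda$ be any connected Riemann surface. Let $(f_t)_{t\in\Lambda}$ be a holomorphic family of monic polynomials of degree $d\geq2$, with holomorphically marked critical points. A marked critical point $c$ is \emph{bound} if $f_t^k(c(t))\equiv f_t^l(c(t))$ for some $k>l\geq 0$, and \emph{free} otherwise. We call the family \emph{synchronous} if, for each $t$, either all free critical points escape to $\infty$ or none does.

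Let $\MM\subset\Lambda$ be the connectedness locus. An \emph{attracting component} is a component of the open set of parameters at which every free critical point is attracted by an attracting cycle in $\C$. The hyperbolic components in $\MM$ are attracting components, but we also allow bound critical points in the Julia set. A \emph{coordinate disk} is a round disk in a chart defined near its closure.

\begin{thm}\label{lc}
Let $\HH$ be an attracting component of a synchronous family. Then $\partial\HH$ is locally connected. For each coordinate disk $D\subset\Lambda$, every component of $\HH\cap D$ is a Jordan domain. In particular, if $\Lambda=\C$ and $\HH$ is bounded, then $\partial \HH$ is a Jordan curve.
\end{thm}

A family is synchronous if any two of its free critical points satisfy a relation $f_t^k(c(t))\equiv f_t^l(c'(t))$. More generally, every \emph{special curve}, meaning a non-isotrivial algebraic family with infinitely many postcritically finite parameters, is synchronous. This is due to Baker and DeMarco \cite{BD} for $\Lambda=\C$, and to Favre and Gauthier \cite{FG} in general.

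Theorem \ref{lc} cannot assert that $\partial\HH$ is always a Jordan curve. For $z\mapsto\rho z+z^2$ over the curve $w^2=\rho(\rho-1)$, the component $\{|\rho|<1\}$ is bounded by a figure eight. We prove nothing here about families with independent free critical points.

The strategy comes from the work of Qiu, Roesch, Wang and Yin on McMullen maps \cite{QRWY}, which is also the model for \cite{W}. One does not build parapuzzles. One shows instead that a failure of local connectivity produces a continuum of maps with the same combinatorics, and that rigidity forces these maps to coincide. In \cite{QRWY,W} the continuum is the impression of a parameter ray, and rigidity is proved with a puzzle designed for the family. We change both points. Our continuum is a limit of pairwise disjoint continua in $\partial\HH$. These eventually miss any finite set of parameters, and this fixes the combinatorics without any parameterization of $\HH$. No special puzzle is needed, because the maps that occur turn out to satisfy the hypotheses of the rigidity theorem of Kozlovski and van Strien \cite{KS}. For the boundary of the central hyperbolic component, related dynamical results were obtained in \cite{CWY2} by means of Fatou trees.

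In Section \ref{cuts}, we define cuts and study their stability along $\partial\HH$.

In Section \ref{dyn}, we describe the maps on $\partial\HH$ outside a countable set.

In Section \ref{loc}, we prove a rigidity statement for these maps (Proposition \ref{rig}) and deduce Theorem \ref{lc}.

In Section \ref{jor}, we show that on the curves of Theorem \ref{main} a component cannot touch itself, which completes the proof.

\section{Attracting components and cuts}\label{cuts}

In Sections \ref{cuts}--\ref{loc} we fix a synchronous family and an attracting component $\HH$ with $\partial\HH\neq\emptyset$. We write $K_t$ and $J_t$ for the filled Julia set and the Julia set of $f_t$. We refer to \cite{M1} for background. The maximum principle, applied to the critical orbits, gives:

\medskip
\noindent(MP) \emph{If a Jordan curve in a closed coordinate disk lies in $\MM$, then so does its inside.}

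\begin{lem}\label{comp}
The set $\HH$ is a component of the interior of $\MM$, and no map in $\HH$ has an indifferent cycle. For each free critical point $c$ there is $q\geq1$ such that $f_s^{iq}(c(s))$ converges on $\HH$, as $i\to\infty$, to an attracting periodic point $a_c(s)$ depending holomorphically on $s$.
\end{lem}

\begin{proof}
Let $\Omega$ be the component of the interior of $\MM$ containing $\HH$. For a suitable $q$, the functions $f_s^{iq}(c(s))$ converge near a point of $\HH$. They are locally bounded on $\Omega$, so they converge on $\Omega$ to a holomorphic fixed point $a_c(s)$ of $f_s^q$. Let $\rho(s)$ be its multiplier. Wherever $|\rho|>1$, the orbit of $c$ must land on $a_c$. This cannot happen on an open set, since $c$ is free. So $|\rho|\leq1$ on $\Omega$, and $|\rho|<1$ by the maximum principle. Thus $\Omega=\HH$. Finally, a map whose critical orbits are all finite or attracted by attracting cycles has no indifferent cycle.
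\end{proof}

In particular $\partial\HH\subset\partial\MM$.

\begin{lem}\label{center}
Let $t\in\partial\HH$. No free critical point of $f_t$ is attracted by an attracting cycle, and every attracting cycle is superattracting. Each component $U$ of the basin of such a cycle contains exactly one preperiodic point, called its center. In Riemann coordinates sending the centers to $0$, the map $f_t:U\to f_t(U)$ has the form $z\mapsto \omega z^e$.
\end{lem}

\begin{proof}
An attracted free critical point would stay attracted near $t$. By synchrony, $t$ would be interior to $\MM$, which is false. So all critical orbits in attracting basins are finite. Hence the attracting cycles are superattracting, and their B\"ottcher maps extend to the whole periodic components. The remaining components are handled by induction: once $f_t(U)$ has a center, it is the only possible critical value in $f_t(U)$.
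\end{proof}

The \emph{internal rays} of such a component $U$ are the images of the open radii. By Roesch and Yin \cite{RY}, a bounded attracting Fatou component of a polynomial is a Jordan domain. So the internal rays of $U$ land, at distinct points. For $t\in\MM$, let $\gamma_t(\theta)$ be the landing point of the external ray of angle $\theta$, when it exists. Rational external rays land. Each repelling periodic point is the landing point of finitely many external rays, at least one, and they are all periodic.

We use the standard stability of rays; see \cite{DH1} and \cite[\S3]{W}.

\begin{lem}\label{stab}
Let $R$ be a periodic ray of $f_t$, $t\in\MM$. Assume that it is either external, or internal and issued from a superattracting point at which the local degree of the return map is constant for parameters near $t$. If $R$ lands at a repelling point and its images contain no critical point, then $\overline R$ persists and moves continuously for parameters near $t$.
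\end{lem}

Indeed, the first part of the ray is given by the B\"ottcher coordinate, any compact part by finitely many pullbacks, and the tail by the linearization at the landing point.

Periodic points do not collide over $\HH$, and periodic rays land there at repelling points. Since $\HH$ is connected, Lemma \ref{stab} gives:

\medskip
\noindent(C) \emph{Whether two given periodic external rays land together, and whether a given one lands at a fixed point of $f_s^p$, is independent of $s\in\HH$.}
\medskip

For $N\geq1$ put
$$Q_N(t)=\{z;\ f_t^{N+N!}(z)=f_t^N(z)\}.$$
Let $Z_N$ be the set of $t\in\Lambda$ for which at least one of the following holds:

$\bullet$ $f_t^{N!}(z)-z$ has a multiple root;

$\bullet$ the cardinality of $Q_N(t)$ is smaller than its maximum over $\Lambda$;

$\bullet$ $Q_N(t)$ contains a marked critical point that does not lie in $Q_N$ for all parameters.

Each condition defines a closed discrete subset of $\Lambda$. For the first one, this is because it fails on $\HH$. Off $Z_N$, the points of $Q_N(t)$ move continuously without collisions, and the local degree of $f_t$ at each of them is locally constant. The set $Z=\bigcup_N Z_N$ is countable. If $t\notin Z$, then $f_t$ has no parabolic cycle and all free critical orbits are infinite.

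Let $t\in\partial\HH$. An external or internal ray $R$ has \emph{level} $N$ if $f_t^{N+N!}(R)=f_t^N(R)$. There are finitely many such rays, and they land in $Q_N(t)$. A \emph{cut} of level $N$ is a simple curve made of two external rays of level $N$, which either land at the same point or are joined by two closed internal rays of level $N$ of one Fatou component. (Cuts are the separation lines of Schleicher's theory of fibers \cite{S}.) The \emph{$N$-pattern} of $f_t$ records two things: which pairs of external angles of level $N$ land together, and which pairs belong to a cut of level $N$.

\begin{pro}\label{pattern}
The $N$-pattern is locally constant on $\partial\HH\setminus Z_N$.
\end{pro}

\begin{proof}
Let $t\in\partial\HH\setminus Z_N$. A point of $Q_N(t)$ is a center exactly when it is eventually mapped to a cycle containing a critical point. So the centers in $Q_N$, and the local degrees along their orbits, persist near $t$. By Lemma \ref{center}, the rays of level $N$ of nearby maps in $\partial\HH$ are therefore in bijection with those of $f_t$, through the B\"ottcher coordinates.

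A periodic ray of level $N$ lands at a fixed point of $f_t^{N!}$. By the snail lemma, this point is repelling or has multiplier $1$. The second case is excluded since $t\notin Z_N$. So Lemma \ref{stab} applies. For parameters in $\partial\HH$ no ray contains a critical value, so the preperiodic rays of level $N$ also move continuously, together with their landing points. All these landing points and centers belong to $Q_N$, which moves without collisions. Hence the incidences between rays of level $N$ do not change.
\end{proof}

\section{Dynamics of the maps on $\partial\HH$}\label{dyn}

We first dispose of indifferent cycles.

\begin{lem}\label{indiff}
If $t\in\partial\HH\setminus Z$ and $f_t$ has an indifferent cycle, then there are arbitrarily small disks around $t$ whose boundaries meet $\partial\HH$ in finite sets.
\end{lem}

\begin{proof}
Let $b$ be an indifferent fixed point of $f_t^p$. It is not parabolic, so it has a holomorphic continuation $b(s)$. Its multiplier $\rho(s)$ is not constant, by Lemma \ref{comp}.

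Suppose that $b(s_n)$ is repelling for a sequence $s_n\to t$ in $\HH$. By (C), the angles landing at fixed points of $f_s^p$ form a finite set independent of $s\in\HH$. So along a subsequence $b(s_n)=\gamma_{s_n}(\theta)$ for one periodic angle $\theta$. The point $\gamma_t(\theta)$ is repelling since $t\notin Z$, and Lemma \ref{stab} gives $b=\gamma_t(\theta)$. This is a contradiction. Hence $\HH\cap D\subset\{|\rho|<1\}$ for a small disk $D$ around $t$, on which we may assume $\rho\neq0$.

Where $0<|\rho|<1$, the cycle attracts a critical point with infinite orbit, and this point is free. By synchrony, $D\cap\{|\rho|<1\}$ is interior to $\MM$. Therefore $\partial\HH\cap D\subset\{|\rho|=1\}$. In a suitable coordinate at $t$, this last set is a finite union of radii.
\end{proof}

For the other parameters we use two known results. A fixed point of a polynomial is called \emph{interior} if no fixed external ray lands at it.

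\begin{thm}[Goldberg--Milnor \cite{GM}]\label{gm}
Let $P$ be a polynomial with connected Julia set and no indifferent cycle. Each component of the complement of the closed fixed external rays contains exactly one interior fixed point.
\end{thm}

The puzzle of \cite{KS} is drawn outside a neighborhood of the attracting cycles. Its pieces are bounded by equipotentials and by periodic or preperiodic rays, external and internal. So the boundary of a piece meets the Julia set in finitely many preperiodic points. A polynomial is \emph{finitely renormalizable} if there is $n_0$ with the following property. Let $V$ be a puzzle piece containing a critical point $c$ whose return time to $V$ is at least $n_0$. Then the component $K_c$ containing $c$ of the non-escaping set of the first return map to $V$ is not periodic.

\begin{thm}[Kozlovski--van Strien {\cite[Theorems 1.1 and 1.3]{KS}}]\label{ks}
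Let $f$ be a finitely renormalizable polynomial with connected Julia set and no indifferent cycle.

1. The Julia set is locally connected, and each of its points is contained in arbitrarily small puzzle pieces.

2. The Julia set carries no invariant line field.

3. A polynomial topologically conjugate to $f$ is quasiconformally conjugate to $f$.
\end{thm}

See also \cite{CDKS} for the underlying theorem on box mappings. Let $\partial^*\HH$ be the set of $t\in\partial\HH\setminus Z$ for which $f_t$ has no indifferent cycle.

\begin{lem}\label{nr}
Let $t\in\partial^*\HH$. Let $G=f_t^p:U\to V$ be a polynomial-like map whose filled Julia set $K_G$ is connected and contains a free critical point $c$. Then $K_G$ contains an attracting periodic point.
\end{lem}

\begin{proof}
Take $q$ and $a_c$ from Lemma \ref{comp}. Passing to an iterate of $G$, we assume that $q$ divides $p$. Fix $s_0\in\HH$, and choose $i$ so that $f_{s_0}^{ip}(c(s_0))$ lies in the Fatou component of $a_c(s_0)$. Put $y(s)=f_s^{ip}(c(s))$ and $y=y(t)$. Then $y\in K_G$, and $y$ is not preperiodic. Take $s_n\to t$ in $\HH$ such that $a_c(s_n)$ converges to a point $a$. This is a non-repelling fixed point of $f_t^p$, hence an attracting one.

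By a \emph{fixed pair} we mean two external rays fixed by $f_t^p$, together with a common landing point.

\textbf{Step 1. No fixed pair separates $y$ from $a$.} By Lemma \ref{stab} a fixed pair persists near $t$, and by (C) it persists throughout $\HH$. For $s\in\HH$ the points $y(s)$ and $a_c(s)$ lie in bounded Fatou components, so they never meet the pair. They are on the same side of it for $s=s_0$, hence for all $s\in\HH$. Since $y$ and $a$ are not on the pair of $f_t$, they are on the same side too.

\textbf{Step 2. The point $a$ belongs to $K_G$.} Straighten $G$ to a polynomial $P$ \cite{DH2}, and identify $K_G$ with the filled Julia set of $P$. Theorem \ref{gm} gives an interior fixed point $b$ of $P$ that is not separated from $y$ by fixed rays of $P$.

Consider an external ray fixed by $f_t^p$ that lands at a point $x\in K_G$. Its tail is an invariant curve outside $K_G$. By Lindel\"of's theorem (see \cite[\S6.1]{Mc}), this curve defines the same access to $x$ as an external ray of $P$. The access is invariant, so that ray is fixed by $P$.

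It follows that $b$ is an interior fixed point of $f_t^p$. It also follows that no fixed pair separates $b$ from $y$. Indeed, such a pair would land in the connected set $K_G$, and the two corresponding fixed rays of $P$ would separate $b$ from $y$ as well. By Step 1, the interior fixed points $a$ and $b$ lie in the same component of the complement of the closed fixed rays of $f_t^p$. Theorem \ref{gm} gives $a=b\in K_G$.
\end{proof}

\begin{pro}\label{fr}
For $t\in\partial^*\HH$, the map $f_t$ is finitely renormalizable.
\end{pro}

\begin{proof}
Take $n_0$ larger than the length of every bound critical orbit. If a critical point $c\in V$ returns to $V$ with return time at least $n_0$, then $c$ is free. Suppose that $K_c$ is periodic, of period $p$ under $f_t$. Let $V'\subset V$ be the pullback of $V$ under $f_t^p$ along $K_c$.

All periodic points in $J_t$ are repelling. So the usual thickening of puzzle pieces \cite{M3} extends $f_t^p:V'\to V$ to a polynomial-like map, whose domain still avoids the attracting cycles. The component of its filled Julia set containing $K_c$ is invariant and contains $c$. It is therefore the connected filled Julia set of a polynomial-like restriction. This contradicts Lemma \ref{nr}.
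\end{proof}

\section{$\partial\HH$ is locally connected}\label{loc}

For $t\in\partial^*\HH$, Theorem \ref{ks} shows that $\gamma_t:\mathbb R/\mathbb Z\to J_t$ is a continuous surjection. Every bounded Fatou component has a center. We say that two such maps have the \emph{same lamination} if their loops $\gamma$ identify the same pairs of angles.

\begin{lem}\label{sep}
Let $t\in\partial^*\HH$. Any two distinct points $x,y\in J_t$ that are not preperiodic are separated by a cut.
\end{lem}

\begin{proof}
The set $K_t$ is a full, locally connected continuum. So $x$ and $y$ are joined by a unique regulated arc $I\subset K_t$; see \cite[Expos\'e II]{DH1}.

Suppose that $I$ crosses a bounded Fatou component $U$, from $u\in\partial U$ to $u'\in\partial U$. Choose two preperiodic internal rays of $U$ separating $u$ from $u'$, and an external ray at each of their landing points. This cut separates $x$ from $y$.

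Otherwise $I\subset J_t$. By Theorem \ref{ks}, some puzzle piece contains $x$ but not $y$. Its boundary meets $I$ at a preperiodic point $z\neq x,y$. The points $x$ and $y$ lie in different components of $K_t\setminus\{z\}$, so two of the rays landing at $z$ separate them.
\end{proof}

\begin{lem}\label{ext}
Let $f,g$ be monic polynomials with connected, locally connected Julia sets, all of whose bounded Fatou components are as in Lemma \ref{center}. If they have the same lamination, then $h=\gamma_g\circ\gamma_f^{-1}$ extends to a homeomorphism of $\C$ that conjugates $f$ to $g$ and is conformal on the Fatou set.
\end{lem}

\begin{proof}
The map $h$ is a conjugacy between the Julia sets. We extend it to the basin of $\infty$ by the B\"ottcher coordinates.

The Jordan curves in the Julia set are exactly the boundaries of the bounded Fatou components. So $h$ matches these boundaries. It preserves their orientation, because it preserves the cyclic order of external angles. Read $h|_{\partial U}$ in centered Riemann coordinates. If $U$ is periodic, it conjugates two power maps, so it is a rotation. For the other components it is, inductively, a lift of a rotation under power maps, hence again a rotation. Thus $h$ extends conformally to each $U$, as a conjugacy. The extension is a homeomorphism, since the diameters of the bounded Fatou components tend to zero.
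\end{proof}

We will use Rickman's lemma \cite[Lemma 2]{DH2}. It says that if a homeomorphism of $\C$ agrees on a compact set $J$ with a quasiconformal homeomorphism and is conformal off $J$, then it is quasiconformal.

\begin{pro}[Rigidity]\label{rig}
If $t,t'\in\partial^*\HH$ have the same $N$-pattern for all $N$, then $f_t$ and $f_{t'}$ are affinely conjugate.
\end{pro}

\begin{proof}
We first show that the laminations agree. For rational angles this is part of the hypothesis. A rational and an irrational ray never land together. Let $\theta,\theta'$ be irrational, with $\gamma_t(\theta)\neq\gamma_t(\theta')$. These points are not preperiodic, so they are separated by a cut of $f_t$. Its two angles separate $\theta$ from $\theta'$, and they also belong to a cut of $f_{t'}$. The latter cut meets $J_{t'}$ only in preperiodic points, so $\gamma_{t'}(\theta)\neq\gamma_{t'}(\theta')$. The roles of $t$ and $t'$ are symmetric, so the laminations are the same.

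By Lemma \ref{ext} the two maps are topologically conjugate. By Proposition \ref{fr} and Theorem \ref{ks}, there is a quasiconformal conjugacy $\psi$ from $f_t$ to $f_{t'}$. It induces a homeomorphism of the circle of external angles that commutes with $\theta\mapsto d\theta$. This is a rotation by a multiple of $1/(d-1)$. So, after conjugating $f_{t'}$ by a rotation to a monic polynomial $g$, we may assume that $\psi\circ\gamma_t=\gamma_g$.

Lemma \ref{ext} now gives a conjugacy $h$ from $f_t$ to $g$, conformal on the Fatou set and equal to $\psi$ on $J_t$. By Rickman's lemma, $h$ is quasiconformal. Its Beltrami coefficient is invariant and supported on $J_t$, so it vanishes by Theorem \ref{ks}. Hence $h$ is affine.
\end{proof}

\begin{pro}\label{conv}
No sequence of pairwise disjoint continua $C_n\subset\partial\HH$ converges, in the Hausdorff topology, to a continuum $X$ with more than one point.
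\end{pro}

\begin{proof}
Suppose that such a sequence exists. All the $C_n$ lie in a compact subset of $\Lambda$, and $X\subset\partial\HH$. The key observation is that a given finite set meets only finitely many $C_n$.

Let $t\in X\setminus Z$. The boundary of any small disk around $t$ meets $C_n$ for all large $n$, so it meets $\partial\HH$ in an infinite set. By Lemma \ref{indiff}, $t\in\partial^*\HH$.

Let $t,t'\in X\setminus Z$ and $N\geq1$. Since $Z_N$ is closed and discrete, $C_n\cap Z_N=\emptyset$ for large $n$. By Proposition \ref{pattern}, the $N$-pattern is then constant on $C_n$. For large $n$, the set $C_n$ contains points close to $t$ and points close to $t'$. Applying Proposition \ref{pattern} at $t$ and at $t'$, we see that $f_t$ and $f_{t'}$ have the same $N$-pattern.

By Proposition \ref{rig}, the maps in the uncountable set $X\setminus Z$ are all affinely conjugate. The centered translate of $f_t$ is holomorphic in $t$ and takes finitely many values on this set. It is therefore constant on $\Lambda$. So $\MM=\Lambda$, which contradicts $\emptyset\neq\partial\HH\subset\partial\MM$.
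\end{proof}

\begin{proof}[Proof of Theorem \ref{lc}]
We use classical plane topology from \cite[Chapters I and VI]{Wh}. Let $D$ be a coordinate disk meeting $\HH$. Put $E=\partial\HH$ if $\HH\subset D$, and $E=\partial D\cup(\partial\HH\cap\overline D)$ otherwise.

\emph{The set $E$ is a continuum.} In the first case, $\HH$ is simply connected by (MP) and Lemma \ref{comp}. In the second case, suppose that a component of $\partial\HH\cap\overline D$ misses $\partial D$. It is then surrounded by a Jordan curve in $D\setminus\partial\HH$. Since $\HH$ is connected and has points on both sides of this curve, the curve meets $\HH$, and so lies in $\HH$. By (MP) its inside lies in $\HH$ too, which is absurd.

\emph{The set $E$ is locally connected.} Otherwise it contains pairwise disjoint continua $C_n$ converging to a nondegenerate continuum $X$ disjoint from all of them. Choose $x\in X\setminus\partial D$ if possible. If not, choose $x$ in the interior of $X$ relative to $\partial D$. In both cases, a small closed disk $\overline B$ around $x$ satisfies $C_n\cap\overline B\cap\partial D=\emptyset$ for all $n$. For large $n$, the set $C_n\cap\overline B$ contains a continuum joining a point near $x$ to $\partial B$. These continua lie in $\partial\HH$, and a subsequence contradicts Proposition \ref{conv}.

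Since $D$ is arbitrary, $\partial\HH$ is locally connected.

Each component $W$ of $\HH\cap D$ is a complementary component of $E$. By Torhorst's theorem, $\partial W$ is locally connected, so a Riemann map of $W$ extends continuously to $\overline\D$. If it identified two boundary points, the corresponding radii would form a Jordan curve in $\overline W$ with points of $\partial W$ inside. By (MP), the inside would be contained in $W$. This is impossible, so $W$ is a Jordan domain.
\end{proof}

The diameters of the complementary components of a locally connected plane continuum tend to zero. If $\HH\not\subset D$, every component of $\HH\cap D$ reaches $\partial D$. So the proof also shows:

\medskip
\noindent(F) \emph{Only finitely many components of $\HH\cap D$ meet a given compact subset of $D$.}

\section{Hyperbolic components on $\mathcal S$ are Jordan disks}\label{jor}

Now let $\Lambda$ be as in Theorem \ref{main}, and let $\HH\subset\MM$ be a hyperbolic component. The set $\MM$ is compact and $\Lambda$ is not. So $c$ is free, and it is the only free critical point. Thus the family is synchronous and $\overline\HH$ is compact. We will use coordinates on $\HH$ of the kind introduced by Milnor \cite{M2} for $\mathcal S_p$.

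Over $\HH$, the B\"ottcher coordinate defines a holomorphic motion of the basin of $\infty$, which extends to the Julia set. So for $s_1,s_2\in\HH$, the map $h=\gamma_{s_2}\circ\gamma_{s_1}^{-1}$ is a conjugacy $J_{s_1}\to J_{s_2}$, and it is the restriction of a quasiconformal homeomorphism of $\C$. It matches the Fatou components containing corresponding points of the critical orbits.

\begin{lem}\label{hyp}
Suppose that $h$ extends, as a conformal conjugacy, to the Fatou components visited by the orbit of $c$. Then $s_1$ and $s_2$ have the same image in $\mathcal S$.
\end{lem}

\begin{proof}
On any other cycle of components the dynamics consists of power maps, and $h$ extends as in Lemma \ref{ext}. The remaining bounded components contain no critical point, so $h$ extends to them by pulling back. We obtain a conjugacy on $\C$ that is conformal on the Fatou set and tangent to the identity at $\infty$. It is quasiconformal by Rickman's lemma, and affine because a hyperbolic Julia set has zero area. Both maps are centered, so it is the identity. It sends $c_i(s_1)$ to $c_i(s_2)$, since each is the only periodic point in its component.
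\end{proof}

The map $\Lambda\to\mathcal S$ is injective off a finite set, and nonconstant holomorphic functions are open. So such a function, defined on an open subset of $\HH$, is injective as soon as any two parameters with the same value satisfy the hypothesis of Lemma \ref{hyp}.

\begin{pro}\label{coord}
The component $\HH$ is a disk. Each $t_0\in\partial\HH$ has a coordinate disk neighborhood $D$ with an injective holomorphic map $\Phi:\HH\cap D\to\D$, such that $|\Phi|\to1$ at $\partial\HH\cap D$ and $\Phi$ has a limit at $t_0$.
\end{pro}

\begin{proof}
\textbf{Case 1. The cycle attracting $c$ contains no $c_i$.} Let $q$ be its period and $\Phi$ its multiplier. The return map to a component of the immediate basin has degree two, so $\Phi$ determines it up to conformal conjugacy. An orientation-preserving conjugacy between expanding circle maps of degree two is unique. So when $\Phi(s_1)=\Phi(s_2)$, the conformal conjugacy agrees with $h$ on the boundary. By Lemma \ref{hyp}, $\Phi$ is injective on $\HH$.

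As $s\to t_0\in\partial\HH$, the cycle can only accumulate on non-repelling cycles of $f_{t_0}$. Such a cycle is not attracting: by Lemma \ref{center} it would contain some $c_i$, and then so would the cycle of $f_s$. The map $f_{t_0}$ has at most one infinite critical orbit, hence at most one indifferent cycle \cite{E}. So $\Phi(s)$ tends to the derivative of $f_{t_0}^q$ on that cycle, which has modulus one. Thus $\Phi:\HH\to\D$ is proper and injective, and the proposition follows.

\textbf{Case 2. The cycle attracting $c$ contains some $c_i$.} Let $l\geq0$ be minimal such that $f_s^l(c(s))$ lies in a periodic Fatou component $U_s$. Let $a(s)$ be the periodic point in $U_s$, and $p$ its period. The point $a(s)$ is an iterate of $c_i(s)$, so it is defined on all of $\Lambda$. Let $B$ be the discrete set of parameters where $c$ lies on its cycle. Off $B$, the local degree $\delta$ of $f_s^p$ at $a(s)$ is constant. The B\"ottcher coordinate $\phi_s$ is locally holomorphic in $s$, and unique up to a $(\delta-1)$-th root of unity.

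\emph{The coordinate.} For $s\in\HH\setminus B$ put
$$\Phi(s)=\phi_s\big(f_s^l(c(s))\big).$$
If $l\geq1$, this makes sense because $\phi_s$ maps $U_s$ conformally onto $\D$. If $l=0$, every critical point of $f_s^p|_{U_s}$ other than $c$ is mapped to $a(s)$. So $c$ lies on the boundary of the maximal B\"ottcher disk. By the maximum principle it is reached along only one radius, and $\Phi(s)$ is the endpoint of that radius.

The function $\Psi=\Phi^{\delta-1}$ is single-valued and holomorphic. The set $B$ meets $\HH$ only if $l=0$. Near such a point $|\Phi(s)|=O(|c(s)-a(s)|)$, so $\Psi$ extends by the value $0$. Moreover $|\Phi(s)|\to1$ as $s\to\partial\HH$, for otherwise $c$ would be attracted at a parameter of $\partial\HH$. Hence $\Psi:\HH\to\D$ is proper.

\emph{Good rays.} Let $t_0\in\overline\HH\setminus B$, and fix a holomorphic choice of $\phi_s$ near $t_0$. Call a periodic angle \emph{good} if the corresponding internal ray of $f_{t_0}$ at $a(t_0)$ is unbroken, lands at a repelling point, and has closure (without $a(t_0)$) disjoint from the orbit of $c$. All but finitely many periodic angles are good. By Lemma \ref{stab}, a good ray persists near $t_0$, together with an external ray landing at the same point.

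\emph{The map $\Phi$ is injective on $\HH$ near $t_0$.} Let $s_1,s_2\in\HH$ be close to $t_0$, with $\Phi(s_1)=\Phi(s_2)$. We claim that $\chi=\phi_{s_2}^{-1}\circ\phi_{s_1}$ extends to a conformal conjugacy on the cycle of $U_{s_1}$. This is clear if $l\geq1$.

Let $l=0$. The map $f_s^{p-1}:f_s(U_s)\to U_s$ is branched only over $a(s)$. So $\chi$ lifts to a B\"ottcher disk of $f_{s_1}(U_{s_1})$ containing $f_{s_1}(c(s_1))$, and the lift sends this point to $f_{s_2}(c(s_2))$. Over this disk, the covering $f_s|_{U_s}$ is obtained from a power map by attaching one more sheet along the radial slit issuing from $\Phi(s)$. The two coverings are thus isomorphic, and $\chi$ lifts once more. Its domain now contains all critical points of the return map. Further lifts only involve unbranched coverings of annuli, and they exhaust $U_{s_1}$. This proves the claim.

On $\partial U_{s_1}$, both $\chi$ and $h$ are orientation-preserving conjugacies between the same expanding circle maps. They agree at the landing point of a good ray. So they coincide there, and hence on the whole cycle. If $l\geq1$, we lift $\chi$ back along the components containing $f_{s_1}^{l-1}(c),\dots,f_{s_1}(c)$. These lifts are univalent, and they match the two orbits of $c$ because $\Phi(s_1)=\Phi(s_2)$. We can therefore lift through the double covering on the component of $c$, choosing the lift that agrees with $h$. Lemma \ref{hyp} now gives the injectivity.

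Applying this at points $t_0\in\HH$, we see that $\HH\setminus\Psi^{-1}(0)$ is a connected finite unbranched covering of $\D\setminus\{0\}$. Hence $\HH$ is a disk.

\emph{The map $\Phi$ has a limit at $t_0\in\partial\HH$.} Suppose that it has two distinct limit values $w_1,w_2\in\partial\D$. Choose two good angles separating them. The two good rays and their external rays form a curve $\Gamma_s$ that moves continuously near $t_0$. The B\"ottcher segment from $a(s)$ to $f_s^l(c(s))$ has angle $\arg\Phi(s)$. When this angle is close to $\arg w_1$ or $\arg w_2$, the segment meets $\Gamma_s$ only at $a(s)$. So $f_s^l(c(s))$ lies on opposite sides of $\Gamma_s$ along two sequences tending to $t_0$. This forces $f_{t_0}^l(c(t_0))\in\Gamma_{t_0}$, contrary to the choice of good angles and to Lemma \ref{center}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t_0\in\partial\HH$. Take $D$ and $\Phi$ from Proposition \ref{coord}, and let $w$ be the limit of $\Phi$ at $t_0$. Let $W$ be a component of $\HH\cap D$ with $t_0\in\partial W$. By Theorem \ref{lc}, $W$ is a Jordan domain. In a Riemann coordinate of $W$, the map $\Phi$ extends by reflection across an arc around $t_0$. Hence $\Phi(W)$ contains all points of $\D$ close enough to $w$. Since $\Phi$ is injective on $\HH\cap D$, there is at most one such $W$.

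By (F), there is exactly one, and $\overline\HH$ coincides with $\overline W$ near $t_0$. So $\overline\HH$ is a compact topological surface with boundary $\partial\HH$. Its interior $\HH$ is a disk. Therefore $\overline\HH$ is homeomorphic to $\overline\D$, and $\partial\HH$ is a Jordan curve.
\end{proof}

\end{document}
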